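\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spech}{Spec^{h}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Kos}{Kos}
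\DeclareMathOperator{\Alg}{Alg}
\newcommand{\unit}{\mathbf 1}
\newcommand{\bK}{\mathbf K}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\fp}{\mathfrak p}

\title[Thick subcategories in characteristic zero]{Thick subcategories of monogenic monoidal triangulated categories in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a monoidal triangulated category which is generated by its unit and whose unit has a Noetherian graded endomorphism ring. Assuming that the category is rational and has a monoidal enhancement, we prove that cohomological support classifies its thick subcategories, satisfies the tensor product property, and realizes the Balmer spectrum. This establishes in characteristic zero the thick subcategory theorem predicted by Hovey--Palmieri--Strickland, with no symmetry or braiding required. The proof carries Rickard idempotents across the formality of the little discs operad, and rests on a Nakayama lemma for modules over Gerstenhaber algebras. As applications, we determine the Balmer spectrum of the category generated by the diagonal bimodule of an algebra with Noetherian Hochschild cohomology, and of the category generated by the unit of a finite tensor category with finitely generated cohomology.
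\end{abstract}

\maketitle

\section{Introduction}

The thick subcategories of perfect complexes over a commutative Noetherian ring were classified by Hopkins and Neeman \cite{Ho,Ne1}, and those of the stable module category of a finite $p$-group by Benson--Carlson--Rickard \cite{BCR}. In both cases the category is \emph{monogenic}, that is, generated by its tensor unit $\unit$, and the answer is read off from the prime ideals of a cohomology ring. Hovey--Palmieri--Strickland proposed that this should be a general phenomenon. Their conjecture on Noetherian stable homotopy categories \cite[Section 6]{HPS} predicts that whenever the graded endomorphism ring of $\unit$ is Noetherian, the thick subcategories correspond to the specialization-closed sets of its homogeneous primes. This prediction has been confirmed for formal commutative dg algebras by Benson--Iyengar--Krause \cite{BIK2}, under a regularity hypothesis by Dell'Ambrogio--Stanley \cite{DS}, and for rational $\EE_\infty$-rings by Mathew \cite{M2}.

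Many monogenic categories in representation theory come with no symmetry, or even a braiding. One example is the category generated by the diagonal bimodule of an algebra, which governs Hochschild support (see \cite{BKSS}). Another is the category generated by the unit of a finite tensor category. Their Balmer spectra are defined in \cite{NVY1}, and are again expected to be cohomological; see \cite[Conjecture E]{NVY2} and \cite{SVW}. In these examples the derived endomorphisms of $\unit$ form only an $\EE_2$-ring. Mathew's method does not apply to such a ring, because monoidal residue fields need not exist: the kernel of a map of $\EE_2$-rings is stable under the Gerstenhaber bracket, and a prime ideal need not be. Nor does formality reduce the question to the commutative case directly, since the map of operads $\EE_1\to\EE_2$ is not formal \cite{TW}.

Our goal is to prove that, in characteristic zero, the classification holds nonetheless.

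\begin{theorem}[Theorem \ref{generation}, Corollary \ref{classification}]\label{main}
Let $\mathcal C$ be an idempotent-complete stable monoidal $\infty$-category with biexact tensor product, and let $\bK^c$ be the thick subcategory generated by $\unit$ in its homotopy category. Suppose that $H=\Hom^*(\unit,\unit)$ is a Noetherian $\QQ$-algebra. For $X\in\bK^c$, let $\supp(X)\subseteq\Spech H$ be the support of the $H$-module $\Hom^*(\unit,X)$.
\begin{enumerate}
\item Support gives a bijection between thick subcategories of $\bK^c$ and specialization-closed subsets of $\Spech H$.
\item We have $\supp(X\otimes Y)=\supp(X)\cap\supp(Y)$ for all $X,Y\in\bK^c$.
\item There is a homeomorphism $\Spc\bK^c\cong\Spech H$ which identifies the Balmer support with $\supp$.
\end{enumerate}
\end{theorem}

When $\mathcal C$ is symmetric monoidal this recovers Mathew's classification, and his nilpotence theorem is an input to our proof.

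The starting point is the idea behind Cai--Vashaw's extension of noncommutative support \cite{CV}: Rickard idempotents commute with all objects even when the tensor product is noncommutative, so that commutative methods can be applied to them. We use this centrality to regard the idempotent $L_X\unit$ of a compact object $X$ as an $\EE_2$-ring. Formality of $\EE_2$ transports $\EE_2$-rings to Gerstenhaber algebras, although it does not transport left modules such as $X$. The transported idempotent can then be tested against the residue fields of the underlying commutative algebra. The main work is to show that, for $X$ supported at a closed point, the idempotent cannot survive at the residue field of that point unless $X=0$.

For categories of algebraic origin we obtain:

\begin{theorem}[Theorems \ref{bimodules} and \ref{stable}]\label{main-app}
Let $\Bbbk$ be a field of characteristic zero.
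\begin{enumerate}
\item If $A$ is a dg $\Bbbk$-algebra with $\HH^*(A)$ Noetherian, then the thick subcategory of $\mathsf D(A^{\rm e})$ generated by $A$ has Balmer spectrum $\Spech\HH^*(A)$.
\item If $A$ is a finite-dimensional self-injective $\Bbbk$-algebra with finitely generated cohomology, then the thick subcategory of the stable category of bimodules generated by $A$ has Balmer spectrum $\Proj\HH^*(A)$.
\item If $\bC$ is a finite tensor category over $\Bbbk$ with finitely generated cohomology, then the thick subcategory of its stable category generated by $\unit$ has Balmer spectrum $\Proj\Ext^*_{\bC}(\unit,\unit)$. The tensor product property holds for $X\otimes Y$ whenever $X$ lies in this subcategory, for arbitrary $Y$.
\end{enumerate}
\end{theorem}

In Section \ref{s-background} we collect background on $\EE_2$-rings and their Rickard idempotents. In Section \ref{s-models} we pass to Gerstenhaber algebras and attach a finite module to each compact object. In Section \ref{s-tensor} we show that the modules orthogonal to it form an ideal for the commutative tensor product. Section \ref{s-nilpotence} proves a uniform nilpotence statement for symmetric powers, from which we deduce the Nakayama lemma in Section \ref{s-nakayama}. We prove Theorem \ref{main} in Section \ref{s-classification} and Theorem \ref{main-app} in Section \ref{s-applications}.

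\begin{remark}[Note on scope]
Characteristic zero and generation by the unit are both essential to the argument. In particular, we do not prove \cite[Conjecture E]{NVY2} for the whole stable category of a finite tensor category. We also make no claim about the classification of localizing subcategories.
\end{remark}

\section{\texorpdfstring{$\EE_2$}{E2}-rings and Rickard idempotents}\label{s-background}

In this section we fix conventions and record the properties of Rickard idempotents that we will transport. Gradings are homological. An \emph{$\EE_2$-ring} means an $\EE_2$-algebra in the derived $\infty$-category $\mathsf D(\QQ)$.

Let $R$ be an $\EE_2$-ring. Its left modules form a rigidly-compactly-generated monoidal triangulated category $\bK$, with unit $\unit=R$ and compact part $\bK^c=\thick(\unit)$. The category in Theorem \ref{main} has this form, with $\pi_*R=H$, by \cite[Section 7.1.2]{HA}. Since $\unit$ generates, we have
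\[
M\otimes M'\in\Loc(M)\cap\Loc(M')
\]
for all $M,M'\in\bK$. Thus every localizing subcategory of $\bK$ is a two-sided ideal, and the same holds for thick subcategories of $\bK^c$.

For a set $\bS$ of compact objects, we call $M$ \emph{$\bS$-local} if $\Hom^*(X,M)=0$ for all $X\in\bS$. The local objects form a localizing subcategory. There are functorial triangles
\[
\varGamma_{\bS}M\to M\to L_{\bS}M\to
\]
with $\varGamma_{\bS}M\in\Loc(\bS)$ and $L_{\bS}M$ local. A compact object $Y$ lies in $\thick(\bS)$ if and only if $L_{\bS}Y=0$ \cite{Ne2}. Tensoring the triangle for $\unit$ with $M$ gives the centrality of Rickard idempotents, as in \cite[Section 3]{CV}:
\begin{equation}\label{central}
L_{\bS}\unit\otimes M\cong L_{\bS}M\cong M\otimes L_{\bS}\unit .
\end{equation}
In particular, $L_{\bS\cup\bS'}\cong L_{\bS}L_{\bS'}$.

The ring $\pi_*R$ acts centrally on $\bK$ by $y\mapsto y\otimes\mathrm{id}$. For homogeneous elements $y_1,\dots,y_c$ of even degree, let $\unit/y_i$ be the cone of $y_i$, and set $\Kos(\mathbf y)=\unit/y_1\otimes\dots\otimes\unit/y_c$. The following facts hold for any such central action; see \cite{BIK1,BIK2}.

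\begin{lemma}\label{koszul}
Suppose that $\pi_*R$ is Noetherian.
\begin{enumerate}
\item An object $M$ lies in $\Loc(\Kos(\mathbf y))$ if and only if each $y_i$ acts locally nilpotently on $\pi_*M$.
\item If $\bS=\{\unit/y:y\in W\}$, then $\pi_*L_{\bS}M=\pi_*M[W^{-1}]$.
\item For compact $X$, we have $\supp(\Kos(\mathbf y)\otimes X)=V(\mathbf y)\cap\supp(X)$.
\end{enumerate}
\end{lemma}

Write $\Alg_{R/}$ for the $\infty$-category of $\EE_2$-rings under $R$, and $\sqcup_R$ for its coproduct. The next lemma is the form of centrality that we need.

\begin{lemma}\label{algebra-level}
\leavevmode
\begin{enumerate}
\item The assignment $\bS\mapsto L_{\bS}\unit$ lifts to a functor from the poset of sets of compact objects to $\Alg_{R/}$.
\item If a map $B\to B'$ in $\Alg_{R/}$ has $\bS$-local cone as a map of left $R$-modules, then so does $C\sqcup_RB\to C\sqcup_RB'$, for every $C\in\Alg_{R/}$.
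\end{enumerate}
\end{lemma}

\begin{proof}
(1): since $\Loc(\bS)$ is a two-sided ideal, the quotient $\bK/\Loc(\bS)$ is a monoidal localization \cite[Proposition 2.2.1.9]{HA}, functorially in $\bS$. The endomorphisms of its unit form the required $\EE_2$-ring.

(2): let $\bZ$ be the $\infty$-category of operadic $\EE_2$-modules over $R$. It is presentably $\EE_2$-monoidal, and its $\EE_2$-algebras are the objects of $\Alg_{R/}$. The forgetful functor from $\bZ$ to $R$-bimodules is monoidal and preserves colimits. See \cite[Corollary 3.4.1.7, Section 3.4.4, Theorem 5.1.3.2]{HA}.

Let $\bZ_0\subseteq\bZ$ consist of the objects whose underlying left module is $\bS$-local. It is the kernel of a colimit-preserving functor, so it is a presentable localizing subcategory. The left module $M\otimes_RM'$ lies in $\Loc(M)$, and $\bZ$ is braided, so $\bZ_0$ is a two-sided ideal. Hence $\bZ\to\bZ/\bZ_0$ is an $\EE_2$-monoidal localization. The induced functor on $\EE_2$-algebras is a left adjoint, and so preserves coproducts. It inverts exactly the maps with local cone, which proves the claim.
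\end{proof}

\section{Gerstenhaber models and transfer of local objects}\label{s-models}

In this section we replace $R$ by a strict model, and express $X$-locality in terms of that model.

By a \emph{Gerstenhaber algebra} we mean a unital commutative dg $\QQ$-algebra with a shifted dg Lie bracket of degree $1$ which is a derivation in each variable. We use formality in the following form.

\begin{theorem}[\cite{Ta,Fr,Hi1,Hi2}]\label{formality}
Gerstenhaber algebras form a model category whose weak equivalences are the quasi-isomorphisms and whose fibrations are the surjections. There is an equivalence $B\mapsto B^\sharp$ from the associated $\infty$-category to that of $\EE_2$-rings. It commutes with the forgetful functors to $\mathsf D(\QQ)$, and identifies the rings $H_*B$ and $\pi_*B^\sharp$.
\end{theorem}

Here formality of the operad is due to Tamarkin, the unital rational version is in \cite{Fr}, and the passage to algebras is due to Hinich.

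A \emph{cell extension} of a Gerstenhaber algebra is obtained by freely adjoining a well-ordered set of generators, where the differential of each generator involves only earlier ones. Cell extensions of $\QQ$ are called \emph{cellular}. Cellular dg modules over a dg algebra are defined in the same way. They are \emph{finite} if there are finitely many generators, and a \emph{cellular submodule} is a dg submodule spanned by some of the generators.

\begin{notation}
Let $P$ be a cellular Gerstenhaber algebra. A \emph{$P$-module} is a dg module over its underlying commutative dg algebra. A \emph{$U$-module} is a dg module over its operadic enveloping algebra $U$. Equivalently, it is a complex $M$ with operations making $P\oplus M$ a square-zero extension of Gerstenhaber algebras. For a word $w=v_1\cdots v_k$ in the generators of $P$, set
\[
\partial_w=[v_1,[v_2,\dots[v_k,-]\dots]],\qquad |w|=k .
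\]
\end{notation}

If $M$ and $M'$ are $U$-modules, then so is $M\otimes_PM'$, with brackets acting by the Leibniz rule. This tensor product is symmetric, so the powers $\Sym^n_PM$ are $U$-modules as well.

A free Gerstenhaber algebra is the symmetric algebra on a shifted free Lie algebra. It follows that a cellular $U$-module with generators $e_i$ is free over $P$ on the elements $\partial_we_i$. By transfinite induction, give each generator of $P$ and of the module a positive integer \emph{height}, larger than the total height of every monomial in its differential. Then the differential strictly lowers total height. In particular, a cellular $U$-module is cellular over $P$. Tensoring with it therefore preserves quasi-isomorphisms, and it is the directed union of its finite cellular $P$-submodules.

Now suppose that $P^\sharp\simeq R$. An \emph{augmented} algebra is a Gerstenhaber algebra $B$ with maps $P\to B\to P$ composing to the identity. It determines a $U$-module $I(B)=\ker(B\to P)$, and a left $R$-module $I^\sharp(B)$, the fibre of $B^\sharp\to R$.

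\begin{proposition}\label{transfer}
Let $X\in\bK^c$ be a finite iterated extension of shifts of $\unit$. There is a finite cellular $U$-module $N$ such that
\[
H_*\Hom_U(N,I(B))\cong\pi_*\RHom_R(X,I^\sharp(B))
\]
for every augmented algebra $B$. If $X\neq0$, then $N$ is not contractible.
\end{proposition}

\begin{proof}
Apply to $X$ the left adjoint of the forgetful functor $\Alg_{R/}\to\bK$. This functor preserves pushouts, and it sends $\Sigma^jR$ to the algebra obtained by freely adjoining one generator. By Theorem \ref{formality}, the result is modelled by a cell extension $A$ of $P$ with finitely many generators $e_1,\dots,e_r$. The map $X\to0$ gives an augmentation of $A$. Subtracting from each $e_j$ its image in $P$, we may assume that the augmentation kills every $e_j$. For augmented $B$ we then have
\begin{equation}\label{corep}
\Map_{\rm aug}(A,B)\simeq\Map_R(X,I^\sharp(B)).
\end{equation}

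Let $N$ be the free $U$-module on the $e_j$, with differential given by the part of $de_j$ which is linear in $e_1,\dots,e_{j-1}$. Augmented maps from $A$ to a square-zero extension $P\oplus M$ are the same as $U$-linear chain maps $N\to M$, and likewise for homotopies. So \eqref{corep} gives
\begin{equation}\label{h0}
H_0\Hom_U(N,M)\cong\pi_0\RHom_R(X,I^\sharp(P\oplus M)).
\end{equation}

Let $\Omega\subseteq\QQ[t,dt]$ consist of the polynomial forms whose restrictions to $t=0$ and $t=1$ vanish. The homotopy pullback $P\times^h_BP$ is modelled by $P\oplus(I(B)\otimes\Omega)$. This contains the square-zero extension $P\oplus I(B)\,dt$ as a quasi-isomorphic subalgebra. Since $(-)^\sharp$ preserves pullbacks, we obtain
\begin{equation}\label{loops}
\Sigma^{-1}I^\sharp(B)\simeq I^\sharp(P\oplus\Sigma^{-1}I(B)).
\end{equation}
Applied to square-zero extensions, \eqref{loops} shows that $M\mapsto I^\sharp(P\oplus M)$ commutes with shifts. For general $B$ it then shows that $I^\sharp(B)\simeq I^\sharp(P\oplus I(B))$. The isomorphism now follows from \eqref{h0}.

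Finally, for $B=P\times P$ we have $I^\sharp(B)\simeq R$. If $X\ne0$ then $\RHom_R(X,R)\ne0$, and so $N$ is not contractible.
\end{proof}

\begin{definition}
With $X$ and $N$ as above, a $U$-module $M$ is \emph{local} if $\Hom_U(N,M)$ is acyclic.
\end{definition}

Thus $I(B)$ is local if and only if $I^\sharp(B)$ is $X$-local.

\section{Tensor products of local modules}\label{s-tensor}

We keep the notation of the previous section. The tensor product over $P$ is not identified by Theorem \ref{formality} with the tensor product over $R$. In this section we show that local modules form an ideal for it all the same, by extracting it from a coproduct of algebras.

\begin{proposition}\label{ideal}
If $M$ is a cellular $U$-module and $M'$ is a local $U$-module, then $M\otimes_PM'$ is local.
\end{proposition}

\begin{proof}
We may assume that $M'$ is cellular. Let $C$ be the cell extension of $P$ on the generators of $M$, with the same differentials. It has a weight grading, with $P$ in weight $0$ and $M$ in weight $1$. The analogous algebra for $M'$ maps to the square-zero extension $P\oplus M'$, isomorphically in weights $0$ and $1$. Adjoining generators of weights $2,3,\dots$ to kill the remaining homology, we obtain a weight-graded cell extension $B$ of $P$ which is quasi-isomorphic to $P\oplus M'$.

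The coproduct $D=C\sqcup_PB$ is a homotopy coproduct, and it is bigraded: $D=\bigoplus D_{ij}$. By Proposition \ref{transfer}, the map $R\to B^\sharp$ has $X$-local cone. By Lemma \ref{algebra-level}(2), so does $C^\sharp\to D^\sharp$. Hence the retraction $D^\sharp\to C^\sharp$ has $X$-local fibre. Since $D\to C$ is surjective, $P\times_CD$ is a homotopy pullback, and this fibre is $I^\sharp(P\times_CD)$. Applying Proposition \ref{transfer} again, we find that
\[
I(P\times_CD)=\bigoplus_{i\geq0,\ j\geq1}D_{ij}
\]
is local. So is its summand $D_{11}$.

Set $W=M\otimes_PM'$. We claim that there is an exact sequence of $U$-modules
\begin{equation}\label{wang}
0\to W\to D_{11}\to\Sigma W\to0 .
\end{equation}
Forgetting differentials, write $D=\Sym(\mathfrak L)$, where $\mathfrak L=\bigoplus\mathfrak L_{ij}$ is the shifted free Lie algebra on all the generators. Then
\[
M=P\otimes\mathfrak L_{10},\qquad M'=P\otimes\mathfrak L_{01},\qquad
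D_{11}=P\otimes\big((\mathfrak L_{10}\otimes\mathfrak L_{01})\oplus\mathfrak L_{11}\big).
\]
So multiplication embeds $W$ in $D_{11}$, with cokernel $P\otimes\mathfrak L_{11}$. Modulo the image of $W$, the bracket $M\times M'\to D_{11}$ is $P$-bilinear by the Leibniz rule. It commutes with the differential, and with the operators $\partial_w$ by the Jacobi identity. It therefore gives a $U$-linear map $\Sigma W\to D_{11}/W$. By Lazard elimination, $\mathfrak L_{10}\oplus\mathfrak L_{01}$ freely generates a Lie subalgebra of $\mathfrak L$ which contains $\mathfrak L_{11}$. Hence the bracket $\mathfrak L_{10}\otimes\mathfrak L_{01}\to\mathfrak L_{11}$ is bijective, and \eqref{wang} follows.

Let $\delta\colon W\to W$ be the desuspended connecting morphism of \eqref{wang} in $\mathsf D(U)$. The maps in \eqref{wang} preserve total height, and the differentials strictly lower it. So if a class in $H_*W$ is represented in height at most $h$, its image under $\delta$ is represented in height at most $h-1$. Thus $\delta$ is locally nilpotent on $H_*W$, and its telescope is zero. Since $N$ is compact, $\delta$ is locally nilpotent on $H_*\Hom_U(N,W)$. It is also invertible there, because $D_{11}$ is local. Therefore $H_*\Hom_U(N,W)=0$.
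\end{proof}

\section{Nilpotence in symmetric powers}\label{s-nilpotence}

This section uses only commutative algebra. Throughout, $P$ is a commutative dg $\QQ$-algebra such that
\begin{equation}\label{local-hyp}
\begin{gathered}
H_*P\text{ has a unit of degree }2,\quad H_0P\text{ is Noetherian and local},\\
H_1P\text{ is finitely generated over }H_0P .
\end{gathered}
\end{equation}
Unadorned tensor products are derived and taken over $P$. For a cycle $a$ in a commutative dg algebra $D$, \emph{killing} $a$ means freely adjoining a graded-commutative variable with differential $a$. Choose cycles $y_1,\dots,y_c$ generating the maximal ideal of $H_0P$, and let $K$ be obtained from $P$ by killing them. A $P$-module is \emph{torsion} if each $y_i$ acts locally nilpotently on its homology. The torsion modules form the category $\Loc(K)$. Consequently, any map from a perfect module to a torsion module factors through an object of $\thick(K)$.

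\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{M2}}]\label{mathew}
For each prime $\fp$ of $H_0P$ there is an even periodic $\EE_\infty$-algebra $\kappa(\fp)$ over $P$ whose $\pi_0$ is the residue field at $\fp$. If $E$ is an algebra in the homotopy category of $P$-modules, then an element of $\pi_*E$ is nilpotent as soon as it is nilpotent in $\pi_*(E\otimes\kappa(\fp))$ for every $\fp$.
\end{theorem}

Write $\kappa$ for the residue field at the maximal ideal. At all other primes we have $K\otimes\kappa(\fp)=0$.

\begin{lemma}\label{tensor-nil}
Let $g$ be a map of perfect $P$-modules whose source or target is a shift of $P$. If $g\otimes\kappa=0$, then $g^{\otimes n}\otimes K=0$ for some $n$.
\end{lemma}

\begin{proof}
After dualizing and shifting, $g$ has the form $P\to Y$. Apply Theorem \ref{mathew} to the class of $g$ in the algebra $K\otimes\bigoplus_nY^{\otimes n}$.
\end{proof}

Recall from \cite[Section 3]{M1} that a map $D\to D'$ of commutative dg algebras is \emph{descendable} if $D$ lies in the thick tensor ideal generated by $D'$. Such maps are closed under composition and base change. Given one, there is an integer $t$ such that a composite of $t$ maps of $D$-modules vanishes whenever each of them vanishes after tensoring with $D'$. The following maps are descendable.
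\begin{enumerate}
\item[(a)] Killing an even cycle whose class is nilpotent, since the cone of a nilpotent endomorphism of $D$ generates $D$.
\item[(b)] Killing any odd cycle. As in \cite{M2}, this is a base change of the augmentation of an exterior algebra on one generator.
\item[(c)] The map $D\to\prod_jD[a_j^{-1}]$, if killing the finitely many even cycles $a_j$ gives an acyclic algebra. In this case $D$ is quasi-isomorphic to the associated finite \v Cech complex.
\end{enumerate}

\begin{lemma}\label{descend}
Let $Y$ be a finite cellular $P$-module, and let $g\colon Y\to P$ satisfy $g\otimes\kappa=0$. There is a descendable map $K\to D$ with $g\otimes D=0$.
\end{lemma}

\begin{proof}
We first find a descendable $K$-algebra which is a finite product, and over each factor of which $Y$ becomes a sum of shifts of the unit. We induct on the number of cells. Write $Y$ as the cone of $b\colon\Sigma^iP\to Y'$, and let $D$ be one factor of an algebra which works for $Y'$. Over $D$, the map $b$ has coordinates represented by cycles $b_1,\dots,b_q$.

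If $b\otimes\kappa=0$, then the classes of the $b_j$ are nilpotent by Lemma \ref{tensor-nil}. We kill them using (a) and (b). Then $b$ vanishes, and its cone has the required form.

If $b\otimes\kappa\neq0$, then the fibre $b'\colon Y''\to\Sigma^iP$ of $b$ satisfies $b'\otimes\kappa=0$. By Lemma \ref{tensor-nil}, $b'$ is tensor-nilpotent over $D$. After killing all the $b_j$, the map $b'$ is also a split epimorphism, so the resulting algebra is acyclic. By (b), killing just the even $b_j$ already gives an acyclic algebra. We now apply (c). On each new factor some coordinate of $b$ is a unit, so again its cone has the required form.

This completes the induction. On each factor, the coordinates of $g$ are nilpotent by Lemma \ref{tensor-nil}, and we kill them using (a) and (b).
\end{proof}

\begin{notation}\label{filtration}
Let $M$ be a cellular $P$-module and $Y\subseteq M$ a cellular submodule. For $0\leq m\leq n$, set
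\[
F^m_n=Y^m\cdot\Sym^{n-m}_PM\subseteq\Sym^n_PM .
\]
This is the cellular submodule spanned by the monomials with at least $m$ factors in $Y$. The graded pieces of this filtration are $\Sym^mY\otimes\Sym^{n-m}(M/Y)$.
\end{notation}

The point of the next proposition is that $s$ does not depend on $n$ or $m$.

\begin{proposition}\label{uniform}
Suppose that $M$ is quasi-isomorphic to $P$, that $Y$ is finite, and that $Y\to M$ vanishes after tensoring with $\kappa$. For each $T\in\thick(K)$ there is an integer $s$ such that
\[
T\otimes F^m_n\to T\otimes F^{m-s}_n
\]
is zero in $\mathsf D(P)$ for all $n\geq m\geq s$.
\end{proposition}

\begin{proof}
The objects $T$ for which some $s$ exists form a thick subcategory: if $s'$ and $s''$ work for two terms of a triangle, then $s'+s''$ works for the third. So we may take $T=K$. By Lemma \ref{descend}, there is a descendable $K$-algebra $D$ over which $Y\to M$ is null-homotopic. It suffices to show that $F^m_n\to F^{m-1}_n$ vanishes over $D$ whenever $m\geq1$. For the rest of the proof we work over $D$.

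Let $CY=Y\oplus\Sigma Y$ be the cone of the identity of $Y$. A null-homotopy extends $Y\to M$ to $CY$, and gives a quasi-isomorphism $CY\oplus M\to M$ which is the identity on $Y\subseteq CY$ and on $M$. In characteristic zero, symmetric powers preserve quasi-isomorphisms of cellular modules. Comparing graded pieces, we see that the pairs $Y\subseteq CY\oplus M$ and $Y\subseteq M$ have quasi-isomorphic filtrations $F^\bullet_n$. We may thus work with the first pair.

Let $h$ be the derivation of $\Sym(CY\oplus M)$ which extends the standard contraction of $CY$ and is zero on $M$. It maps $F^m_n$ into $F^{m-1}_n$. The operator $\epsilon=dh+hd$ multiplies a monomial by its number of factors in $CY$. So for $m\geq1$ it is an automorphism of the complex $F^m_n$, and $h\epsilon^{-1}$ is a null-homotopy of $F^m_n\to F^{m-1}_n$.
\end{proof}

\section{A Nakayama lemma for Gerstenhaber modules}\label{s-nakayama}

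In this section, $P$ is a cellular Gerstenhaber algebra satisfying \eqref{local-hyp}. We will show that certain endomorphisms of finite $U$-modules, whose coefficients are nilpotent, are themselves nilpotent. The difficulty is that iterating such an endomorphism differentiates its coefficients arbitrarily often. However, the average number of derivatives per coefficient stays bounded. This is a derived version of the counting argument for local nilpotence in differential polynomial rings; compare \cite{BMS}.

\begin{theorem}\label{nakayama}
Let $J\to P$ be a map of $U$-modules, with $J$ cellular. Suppose that $J$ is torsion and that $J\otimes\kappa\to\kappa$ is zero. Let $N$ be a finite cellular $U$-module whose identity factors through $J\otimes_PN\to N$ in $\mathsf D(U)$. Then $N$ is contractible.
\end{theorem}

\begin{proof}
By adjoining cells, factor $J\to P$ as $J\subseteq M\to P$, where $M$ is a cellular $U$-module and $M\to P$ is a quasi-isomorphism. Choose a $U$-linear chain map $\psi\colon N\to J\otimes N$ whose composite $\varphi\colon N\to N$ is homotopic to the identity. Define $\psi_n\colon N\to\Sym^nM\otimes N$ by $\psi_0=\mathrm{id}$ and by the composites
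\[
\psi_n\colon N\xrightarrow{\psi}J\otimes N\xrightarrow{1\otimes\psi_{n-1}}J\otimes\Sym^{n-1}M\otimes N\to\Sym^nM\otimes N .
\]
These are $U$-linear chain maps, and $\varphi^{n+1}$ factors through
\[
\chi_n=(1\otimes\psi_n)\psi\colon N\to J\otimes\Sym^nM\otimes N .
\]
It is therefore enough to show that $\chi_n$ is null-homotopic for some $n$.

\emph{Locating the image of $\chi_n$.} Let $e_1,\dots,e_r$ be the generators of $N$, in order. We can write
\[
\psi(e_j)=\sum x\otimes\partial_we_i,\qquad de_j=\sum a\,\partial_we_i,
\]
with $x\in J$ and $a\in P$, and with $i<j$ in the second sum. Only finitely many elements $x$ and words $w$ occur. Let $\Xi$ be the set of these $x$, and let $\ell\geq1$ bound the lengths of these words. From now on, all words are taken in the finite set of letters which occur here. Choose a finite cellular $P$-submodule $Y\subseteq J$ containing $\partial_wx$ for all $x\in\Xi$ and $|w|\leq4\ell$. Form $F^m_n\subseteq\Sym^nM$ as in Notation \ref{filtration}.

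By induction and the Leibniz rule, $\psi_n(e_j)$ is a $\QQ$-linear combination of terms
\[
(\partial_{w_1}x_1)\cdots(\partial_{w_n}x_n)\otimes\partial_{w_0}e_i,
\qquad x_k\in\Xi,\quad \sum_k|w_k|\leq n\ell .
\]
For $|w|\leq\ell$ and $n\geq1$, the element $\psi_n(\partial_we_j)$ has the same form, with total length at most $2n\ell$. In each of its terms, fewer than $n/2$ of the words have length greater than $4\ell$. Hence
\begin{equation}\label{average}
\chi_{2m}(e_j)\in Y\otimes F^m_{2m}\otimes N\qquad\text{for all }j\text{ and all }m\geq1 .
\end{equation}

\emph{Choosing the constants.} We choose finite cellular $P$-submodules
\[
Y=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_{2r}\subseteq J
\]
such that, for $1\leq j\leq r$:
\begin{enumerate}
\item $Y_{2j-2}\to Y_{2j-1}$ factors in $\mathsf D(P)$ through some $T_j\in\thick(K)$;
\item $\partial_wY_{2j-1}\subseteq Y_{2j}$ whenever $|w|\leq\ell$.
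\end{enumerate}
For (1), note that $Y_{2j-2}\to J$ factors through some such $T_j$, because $J$ is torsion. Since $T_j$ and $Y_{2j-2}$ are compact, the factorization already takes place in a finite cellular submodule of $J$. For (2), the Leibniz rule shows that it is enough to include finitely many elements.

The map $Y\to M$ factors through $J$, so it vanishes after tensoring with $\kappa$. By Proposition \ref{uniform}, there is one integer $s$ which works for all of $T_1,\dots,T_r$. Set $q=s+\ell$, $m=rq$, and $n=2m$, and consider the subcomplexes
\[
Z(i,k)=Y_i\otimes F^k_n\otimes N\subseteq J\otimes\Sym^nM\otimes N .
\]
By (1), the inclusion
\begin{equation}\label{zero-step}
Z(2j-2,k)\to Z(2j-1,k-s)\quad\text{is zero on homology.}
\end{equation}
By (2) and the Leibniz rule,
\begin{equation}\label{operator-step}
\partial_wZ(2j-1,k)\subseteq Z(2j,k-\ell)\quad\text{whenever }|w|\leq\ell .
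\end{equation}

\emph{Constructing the homotopy.} We define a $U$-linear map $h$ of degree $1$ with $\chi_n=dh+hd$, one generator at a time, in such a way that
\[
h(e_j)\in Z(2j-1,\,m-(j-1)q-s).
\]
Suppose that $h$ has been defined on $e_1,\dots,e_{j-1}$. Then $\chi_n(e_j)-h(de_j)$ is a cycle. By \eqref{average} and \eqref{operator-step}, it lies in $Z(2j-2,\,m-(j-1)q)$. By \eqref{zero-step}, it is the boundary of an element of $Z(2j-1,\,m-(j-1)q-s)$, which we take as $h(e_j)$. After $r$ steps we obtain the desired null-homotopy.
\end{proof}

\section{Classification of thick subcategories}\label{s-classification}

We now return to an $\EE_2$-ring $R$ and its module category $\bK$. We first treat objects supported at one closed point, and then globalize.

\begin{proposition}\label{local}
Suppose that $\pi_*R$ satisfies the conditions in \eqref{local-hyp}, and let $y_1,\dots,y_c$ generate the maximal ideal of $\pi_0R$. If $X$ is a nonzero object of $\thick(\Kos(\mathbf y))$, then $\Kos(\mathbf y)\in\thick(X)$.
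\end{proposition}

\begin{proof}
Replacing $X$ by $X\oplus\Sigma X$, we may assume that $X$ is a finite iterated extension of shifts of $\unit$. By Lemma \ref{algebra-level}(1) and Theorem \ref{formality}, the map $R\to L_X\unit$ is modelled by a map of Gerstenhaber algebras $P\to F$ with $P$ cellular. Let $J\to P$ be a cellular model for its fibre in $U$-modules. Since $\varGamma_X\unit\in\Loc(\Kos(\mathbf y))$, the kernel and cokernel of $H_*P\to H_*F$ are torsion. Hence $J$ is torsion.

Let $N$ be the module attached to $X$ by Proposition \ref{transfer}. Applying that proposition to $P\times F$ shows that $F$ is a local $U$-module. By Proposition \ref{ideal}, $F\otimes_PN$ is local. Thus $N\to F\otimes_PN$ is zero in $\mathsf D(U)$, and the identity of $N$ factors through $J\otimes_PN$.

We claim that $F\otimes\kappa=0$. If not, the ring map $\pi_*\kappa\to\pi_*(F\otimes\kappa)$ is injective, as its source is a graded field. Then $J\otimes\kappa\to\kappa$ is zero, and $N$ is contractible by Theorem \ref{nakayama}. This contradicts $X\neq0$, and proves the claim. Applying Theorem \ref{mathew} to the unit of $F\otimes K$, we obtain $F\otimes K=0$.

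It remains to carry this vanishing back to $\bK$. For $S\subseteq\{1,\dots,c\}$, let $R_S$ be the localization of $\unit$ away from $X$ and the objects $\unit/y_i$ with $i\in S$. These form a cube in $\Alg_{R/}$, by Lemma \ref{algebra-level}(1). Let $(F_S)$ be the corresponding cube of Gerstenhaber algebras under $P$, so that
\[
H_*F_S=H_*F[y_i^{-1}:i\in S].
\]
Let $T$ be its total fibre, as a $P$-module. Inverting any $y_i$ makes $T$ acyclic, so $T$ is torsion. Also $F_S\otimes K=0$ for $S\neq\varnothing$, so $T\otimes K\simeq F\otimes K=0$. Hence $T=0$.

The two cubes agree in $\mathsf D(\QQ)$, so the total fibre of $(R_S)$ vanishes too. Therefore $L_X\unit=R_\varnothing$ lies in the thick subcategory generated by the $R_S$ with $S\neq\varnothing$. Each of these is annihilated by tensoring with $\Kos(\mathbf y)$. By \eqref{central}, we conclude that $L_X\Kos(\mathbf y)=0$.
\end{proof}

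\begin{theorem}\label{generation}
Let $R$ be an $\EE_2$-ring over $\QQ$ with $\pi_*R$ Noetherian. If $X,Y\in\bK^c$ and $\supp(Y)\subseteq\supp(X)$, then $Y\in\thick(X)$.
\end{theorem}

\begin{proof}
Let $R'=R\otimes_\QQ\QQ[u^{\pm1}]$ with $|u|=2$. Then $\pi_0R'\cong\pi_{\rm even}R$ is Noetherian, and $\pi_1R'\cong\pi_{\rm odd}R$ is finitely generated over it. The base changes $X'$ and $Y'$ satisfy the same containment of supports. Over $R$ they restrict to coproducts of shifts of $X$ and of $Y$. So $Y'\in\thick(X')$ implies $Y\in\Loc(X)$, and hence $Y\in\thick(X)$. We may therefore assume that $\pi_*R$ has a unit of degree $2$, and take supports over $\pi_0R$.

Suppose for contradiction that $M=L_XY$ is nonzero. Choose a prime $\fp$ which is minimal with $(\pi_*M)_\fp\neq0$, and let $\mathbf y$ generate $\fp$. By \eqref{central}, $M\in\Loc(Y)$, so $\fp\in\supp(Y)\subseteq\supp(X)$. Let $R_\fp$ be the $\EE_2$-ring obtained by inverting $\pi_0R\setminus\fp$. The $R_\fp$-module $(\Kos(\mathbf y)\otimes X)_\fp$ is nonzero by Lemma \ref{koszul}(3). By Proposition \ref{local}, it generates $\Kos(\mathbf y)_\fp$. Restricting to $R$, we obtain $\Kos(\mathbf y)_\fp\in\Loc(X)$.

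By the minimality of $\fp$, each $y_i$ acts locally nilpotently on $\pi_*M_\fp$. Lemma \ref{koszul}(1) gives
\[
M_\fp\in\Loc(\Kos(\mathbf y)_\fp)\subseteq\Loc(X).
\]
But $M_\fp$ lies in $\Loc(M)$, and so is $X$-local. Thus $M_\fp=0$, a contradiction.
\end{proof}

\begin{corollary}\label{classification}
The three statements of Theorem \ref{main} hold.
\end{corollary}

\begin{proof}
(1): every closed subset is the support of a Koszul object, so every specialization-closed subset arises from a thick subcategory. Conversely, suppose that $\supp(Y)$ is contained in the union of the supports of the objects of a thick subcategory $\mathbf I$. Since $\supp(Y)$ has finitely many generic points, it is contained in $\supp(X)$ for a single $X\in\mathbf I$. Then $Y\in\mathbf I$ by Theorem \ref{generation}.

(2): write $\supp(X)=V(\mathbf y)$. Then $X$ and $\Kos(\mathbf y)$ generate the same thick subcategory, and hence so do $X\otimes Y$ and $\Kos(\mathbf y)\otimes Y$. Now apply Lemma \ref{koszul}(3).

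(3): by (2), each $\bP_\fp=\{X:\fp\notin\supp(X)\}$ is a prime ideal, and by (1) these are distinct. Let $\bP$ be any prime ideal, corresponding to the subset $W$. By (2), if two closed sets are not contained in $W$, then neither is their intersection. As $\Spech H$ is Noetherian, there is a smallest closed set not contained in $W$. It is irreducible, and if $\fp$ is its generic point then $\bP=\bP_\fp$. The bijection $\fp\mapsto\bP_\fp$ carries $\supp(X)$ to the Balmer support of $X$. These sets generate the two topologies, so it is a homeomorphism.
\end{proof}

\begin{remark}
In particular $\Spc\bK^c$ is Noetherian. By \cite[Sections 4 and 5]{CV}, it follows that $\supp$ has a unique extension to $\bK$ which is both faithful and tensorial, namely the one defined by Rickard idempotents.
\end{remark}

\section{Applications to bimodules and finite tensor categories}\label{s-applications}

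In this section, $\Bbbk$ is a field of characteristic zero. For a dg $\Bbbk$-algebra $A$, the derived $\infty$-category $\mathsf D(A^{\rm e})$ of bimodules is monoidal under $\otimes^{\mathbf L}_A$. Its unit is $A$, with graded endomorphism ring $\HH^*(A)$. Theorem \ref{main} therefore specializes to the following.

\begin{theorem}\label{bimodules}
If $\HH^*(A)$ is Noetherian, then Hochschild support classifies the thick subcategories of $\thick(A)\subseteq\mathsf D(A^{\rm e})$, satisfies the tensor product property on $\thick(A)$, and identifies its Balmer spectrum with $\Spech\HH^*(A)$.
\end{theorem}

To pass to stable categories, let $\bC$ be either a finite tensor category, or the category of finite-dimensional bimodules over a finite-dimensional self-injective algebra $A$. In the second case set $\unit=A$. Let $H=\Ext^*_{\bC}(\unit,\unit)$. We say that cohomology is \emph{finitely generated} if $H$ is Noetherian and $\Ext^*_{\bC}(\unit,Y)$ is a finitely generated $H$-module for all $Y\in\bC$. For a finite tensor category, let $V(Y)\subseteq\Proj H$ be the support of $\Ext^*_{\bC}(Y,Y)$ under the action $\zeta\mapsto\zeta\otimes\mathrm{id}_Y$.

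\begin{theorem}\label{stable}
Suppose that cohomology is finitely generated, and let $\underline{\bE}$ be the thick subcategory of the stable category $\underline{\bC}$ generated by $\unit$. Then the thick subcategories of $\underline{\bE}$ correspond to the specialization-closed subsets of $\Proj H$, and $\Spc\underline{\bE}\cong\Proj H$. If $\bC$ is a finite tensor category, then
\[
V(X\otimes Y)=V(X)\cap V(Y)\qquad\text{for all }X\in\underline{\bE}\text{ and }Y\in\underline{\bC}.
\]
\end{theorem}

\begin{proof}
Let $\bD=\mathsf D^{\rm b}(\bC)$, and let $\bD_0$ consist of the bounded complexes of projectives, so that $\underline{\bC}\simeq\bD/\bD_0$. Set $\bE=\thick(\unit)\subseteq\bD$ and $\bE_0=\bE\cap\bD_0$. Choose homogeneous elements $z_1,\dots,z_c$ of even degree which generate $H^{>0}$ up to radical.

For each simple object $S$, the $H$-module $\Hom^*(\Kos(\mathbf z),S)$ is finitely generated and is killed by a power of each $z_i$. It is thus finite-dimensional, and so $\Kos(\mathbf z)\in\bD_0$. On the other hand, projectives are injective, so $\Hom^*(X,Q)$ is bounded for all $X\in\bD$ and $Q\in\bD_0$. By Theorem \ref{main}, these two facts show that $\bE_0$ consists of the objects supported in $V(\mathbf z)$.

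Boundedness also shows that any map $X\to Q$ with $X\in\bE$ and $Q\in\bD_0$ extends successively over cones of powers of the $z_i$. It therefore factors through an object of $\bE_0$. It follows that $\bE/\bE_0\to\underline{\bC}$ is fully faithful, with dense image in $\underline{\bE}$. So the thick subcategories and prime ideals of $\underline{\bE}$ correspond to those of $\bE$ which contain $\bE_0$, and the first two claims follow from Theorem \ref{main}.

For the last claim, $X\oplus\Sigma X$ comes from $\bE$, so $X$ generates the same thick subcategory of $\underline{\bC}$ as some $\Kos(\mathbf y)$. The set $V(-)$ depends only on the thick subcategory which an object generates. The standard formula for Koszul objects then gives
\[
V(X\otimes Y)=V(\Kos(\mathbf y)\otimes Y)=V(\mathbf y)\cap V(Y).
\]
Taking $Y=\unit$ identifies $V(X)$ with $V(\mathbf y)\cap\Proj H$.
\end{proof}

\begin{example}
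Let $A$ be the Iwahori--Hecke algebra of a symmetric group over $\mathbb C$, at a root of unity $q\neq1$. This algebra is symmetric, and Linckelmann proved that its cohomology is finitely generated \cite{Li}. By Theorem \ref{stable}, the thick subcategory of the stable category of bimodules generated by $A$ has Balmer spectrum $\Proj\HH^*(A)$. In particular, two bimodules in this subcategory have projective tensor product over $A$ precisely when their Hochschild supports in $\Proj\HH^*(A)$ are disjoint. The argument needs no Hopf structure on $A$ and no computation of $\HH^*(A)$.
\end{example}

\end{document}
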